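\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\CO}{\mathcal O}
\newcommand{\CD}{\mathcal D}
\newcommand{\CM}{\mathcal M}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\diam}{\operatorname{diam}}

\title{Spectral gaps of frustration-free mean-field Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the spectral gap problem for frustration-free quantum spin systems in which every $k$-tuple of $N$ sites has the same interaction. The gap is always comparable to $N^{-\kappa}$ for a rational number $\kappa$, which is computable. The exponents that occur are exactly $0$ and the rational numbers $\kappa\ge 1$, and the system is gapped if and only if its scheme of product ground states is smooth. As an application, all-to-all random circuits built from any gate set approach a $t$-design over the group they generate in polynomial time, for each fixed $t$.
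\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The spectral gap problem asks how the gap above the ground space of a quantum spin system behaves as the number of sites grows. For translation-invariant lattice systems it is undecidable whether the gap stays open \cite{cpw15,bclp20}, so complete answers can exist only for restricted classes. The best studied class consists of the frustration-free systems, for which one has the finite-size criteria that began with Knabe \cite{kna88}; see also \cite{ll24}. Bravyi and Gosset \cite{bg15} classified the gapped frustration-free chains of qubits with nearest-neighbour interaction. They asked for a classification in higher local dimension, and for the actual scaling of the gap when it closes.

The same two questions arise for mean-field systems, where all sites interact with each other. Here the usual method is a harmonic approximation around a product state. Manai and Warzel \cite{mw23} justified it for qubit models whose classical energy has finitely many non-degenerate minima. In general, mean-field gaps can close polynomially or exponentially \cite{bs12}. Frustration-free mean-field systems include the moment operators of all-to-all random circuits, as Brown and Viola observed \cite{bv10}. They treated universal gate sets by a mean-field ansatz, and noted that it lacked a rigorous justification. Particular models have been handled by other means, for instance in \cite{lz26}. For a general frustration-free interaction, however, the product ground states form a projective scheme that may be positive-dimensional, singular and non-reduced, and the harmonic approximation does not determine the gap.

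This paper answers both questions for all frustration-free mean-field systems. Let $h\neq0$ be a positive semidefinite operator on $(\IC^d)^{\otimes k}$. For $N\ge k$, consider the operator
$$H_N=N^{1-k}\sum_{i_1,\dots,i_k\ \mathrm{distinct}}h_{i_1\cdots i_k}$$
on $(\IC^d)^{\otimes N}$, where $h_{i_1\cdots i_k}$ acts as $h$ on the indicated sites. We call $h$ \emph{frustration-free} if $\ker H_N\ne0$ for all $N$. The \emph{gap} $\gamma_N$ is the least positive eigenvalue of $H_N$. We write $a\lesssim b$ if $a\le Cb$ with $C$ independent of $N$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

\begin{thm}\label{main}
If $h$ is frustration-free, there is a rational number $\kappa=\kappa(h)\ge0$ such that
$$\gamma_N\asymp N^{-\kappa}.$$
There is an algorithm that computes $\kappa(h)$ when the entries of $h$ are algebraic numbers.
\end{thm}

In particular, the gap is never exponentially small, and it has the same order along every sequence of system sizes. To describe the exponent, let $X_h\subset\IP^{d^2-1}$ be the subscheme of the projective space of $d\times d$ matrices $A$ defined by the entries of
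$$h\,A^{\otimes k}=0.$$
A matrix $A$ satisfies these equations exactly when the product state proportional to $(AA^*)^{\otimes N}$ has zero energy.

\begin{thm}\label{exponents}
For frustration-free $h$, the conditions below are equivalent:
\begin{enumerate}
\item the system is gapped, that is, $\kappa(h)=0$;
\item $\kappa(h)<1$;
\item the scheme $X_h$ is smooth.
\end{enumerate}
Every rational number $\kappa\ge1$ is the exponent of some frustration-free $h$ with $d=9$.
\end{thm}

\begin{rmk}
Smoothness includes reducedness. For the Heisenberg ferromagnet, $X_h$ is the Segre variety, so $\kappa=0$. For $h=|11\rangle\langle11|$ on two qubits, $X_h$ is a non-reduced line and $\gamma_N=2/N$. We make no claim about the running time of the algorithm, or about the convergence of $N^\kappa\gamma_N$.
\end{rmk}

Both theorems come from a result on polynomial division. Let $S=\IC[z_0,\dots,z_n]$ with $n\ge1$. We give each $S_N$ the Bombieri norm, for which the monomials are orthogonal and $\|z^\alpha\|^2=\alpha!/N!$. Let $p_1,\dots,p_r\in S_k$ be forms, not all zero. They generate an ideal $I$ and define a subscheme $X\subset\IP^n$. Denote by $\sigma_N$ the least positive singular value of the Macaulay map
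$$T:S_{N-k}^r\to S_N,\qquad Ta=\sum_ip_ia_i.$$
Thus $\sigma_N^{-1}$ is the best constant for solving $Ta=f$ with $f\in I_N$.

\begin{thm}\label{division}
There is a rational number $\nu\ge0$ such that $\sigma_N\asymp N^{-\nu/2}$. It is computable when the $p_i$ have algebraic coefficients. If $X$ is non-empty and smooth, then $\nu=1$. If $X$ is not smooth, then $\nu\ge2$.
\end{thm}

To prove it, we magnify $\IP^n$ by a factor of order $\sqrt N$ around a variable point. The magnified ideals, their syzygy modules and the graphs of the maps $T$ all lie in compact flat families. The dimensions of the spaces of sections are constant in these families, so orthonormal resolutions vary continuously, even through non-reduced limits. This lets us compare $\sigma_N$, from above and from below, with the solution of a linear algebra problem whose size does not depend on $N$.

The relation between symmetric ground spaces and homogeneous ideals also appears in \cite{fer26}, where the ground state degeneracy is computed as a Hilbert function. On the analytic side, the closest work is the recent solution of the Arveson--Douglas conjecture \cite{bd26,dft26a,dft26b}. In particular, Ding, Fang and Tang use uniform division on shrinking balls and Hilbert schemes, and we claim no priority for that way of bounding solutions of division problems. We do not use their results. The exact order of $\sigma_N$ requires the two-sided comparison of Proposition \ref{finite}. Our other tools are Douady's privileged neighbourhoods \cite{dou66}, cohomology with bounds as in \cite[\S7.6]{hor90}, and peak sections as in \cite{tia90}.

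We give two applications. Fix $t\ge1$ and a probability measure $\lambda$ on $U(d^k)$ that is invariant under inversion. At each step of a random circuit on $N$ sites, do nothing with probability $1/2$, and otherwise apply a gate drawn from $\lambda$ to a uniformly random ordered $k$-tuple of distinct sites. Let $G_N$ be the closed group generated by the gates in the support of $\lambda$, placed on all tuples. Let $M_N$ and $\Pi_N$ be the averages of $(U\otimes\bar U)^{\otimes t}$ over one step and over the Haar measure of $G_N$, respectively. Polynomial convergence is well known for universal gate sets \cite{bhh16}. The next statement needs no information about $G_N$.

\begin{cor}\label{circuits}
Unless all gates are scalar, there is a rational $\kappa\in\{0\}\cup[1,\infty)$, depending on $\lambda$ and $t$, such that
$$1-\|M_N-\Pi_N\|\asymp N^{-1-\kappa}.$$
After $O\big(N^{1+\kappa}(N+\log(1/\delta))\big)$ steps the circuit is a $\delta$-approximate $t$-design over $G_N$ in the diamond norm.
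\end{cor}

The second application concerns ferromagnetic interactions on arbitrary graphs, including chains.

\begin{cor}\label{graphs}
Let $k=2$, and let $h$ be frustration-free with $\ker h\subset\Sym^2\IC^d$. There is $c>0$ such that, for every connected graph $G$ on $N\ge2$ vertices with arbitrarily oriented edges, the gap of $H_G=\sum_{(i,j)\in G}h_{ij}$ is at least $c\,N^{-1-\kappa(h)}/\diam G$.
\end{cor}

Section \ref{sec2} translates the gap problem into a division problem. Section \ref{sec3} contains the local estimates, and Section \ref{sec4} glues them and proves that the exponent exists. We determine its possible values in Section \ref{sec5}, and derive the two corollaries in Section \ref{sec6}.

\section{Hamiltonians and polynomial division}\label{sec2}

In this section we express $\gamma_N$ through $\sigma_N$, and we introduce a local version of the division problem.

Let $V$ be a Hermitian space with orthonormal basis $z_0,\dots,z_n$. Identify $S_N$ with the symmetric tensors in $V^{\otimes N}$, so that a product of polynomials is the orthogonal projection of their tensor product. The induced norm is the Bombieri norm, which is therefore unitarily invariant and submultiplicative. Let $|f|$ be the pointwise Fubini--Study norm of $f\in S_N=H^0(\IP^n,\CO(N))$, and let $dV$ be the invariant probability measure. Then
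\begin{equation}\label{bombieri}
\sup_{\IP^n}|f|\le\|f\|,\qquad \|f\|^2=\dim S_N\int_{\IP^n}|f|^2\,dV.
\end{equation}

\begin{lem}\label{symmetric}
Suppose that $h=\sum_iv_iv_i^*$ acts on $V^{\otimes k}$, and let $p_i\in S_k$ be the symmetrization of $v_i$. Then on $\Sym^NV$,
$$H_N=N^{1-k}\frac{N!}{(N-k)!}\,TT^*.$$
\end{lem}
\begin{proof}
If $f$ is symmetric, so is $(v_i^*\otimes1)f$, and this tensor is the $i$-th component of $T^*f$. Hence $\|T^*f\|^2=\langle h_{1\cdots k}f,f\rangle$. All $N!/(N-k)!$ terms of $H_N$ have the same expectation in $f$, and $H_N$ preserves $\Sym^NV$.
\end{proof}

The other symmetry types are handled by the standard device of symmetric purification; compare \cite{ckmr07}.

\begin{lem}\label{purify}
For each $h$ there are forms $p_i$ of degree $k$ in $d^2$ variables, not all zero, such that $\gamma_N\asymp N\sigma_N^2$ and $X$ is the complex conjugate of $X_h$. The operator $h$ is frustration-free if and only if $X\ne\varnothing$.
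\end{lem}
\begin{proof}
Let $V$ be the space of $d\times d$ matrices with the Hilbert--Schmidt norm and its standard basis. Let $\tilde h$ be left multiplication by $h$ on $V^{\otimes k}$. The associated Hamiltonian is left multiplication by $H_N$ on $V^{\otimes N}$, and $\Sym^NV$ consists of the operators that commute with permutations of the sites. Every spectral projection of $H_N$ is such an operator. Therefore left multiplication by $H_N$ on $\Sym^NV$ has the same set of eigenvalues as $H_N$.

Apply Lemma \ref{symmetric} to $\tilde h$, taking for $v_i$ the columns of $\tilde h^{1/2}$. This gives $\gamma_N\asymp N\sigma_N^2$. The entries of $hA^{\otimes k}$ span the same space as the forms $A\mapsto\langle A^{\otimes k},v_i\rangle$, which are the $p_i$ with conjugated coefficients. Finally, $\ker H_N\ne0$ if and only if $I_N\ne S_N$. By the Nullstellensatz, this holds for all $N$ exactly when $X\ne\varnothing$.
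\end{proof}

Until the end of Section \ref{smoothsec} we work with arbitrary forms $p_i$. We scale them so that $\sum\|p_i\|^2\le1$, which gives $\sigma_N\le1$.

For $0<\eps\le1$, a \emph{frame of scale $\eps$} is a matrix
$$g=U\diag(1,\eps,\dots,\eps),\qquad U\in U(n+1).$$
It defines a chart $w\mapsto[g(1,w)]$, $w\in\IC^n$. The \emph{centre} of $g$ is the point $w=0$. We put $f^g=f\circ g$ and $T^ga=\sum p_i^ga_i$. A form is regarded as a function of $w$ by evaluating it at $(1,w)$. We write $B_\rho=\{|w|<\rho\}$.

Let $m\ge k$ be an integer, which will be chosen in Section \ref{sec3}.

\begin{defi}
For $0<\rho\le1$ and $C\ge1$, let $\CD(\rho,C)$ be the set of pairs $(\eps,\mu)\in(0,1]^2$ with the following property. For each frame $g$ of scale $\eps$ and each $q\in I_m^g$, there is a holomorphic map $a:B_\rho\to\IC^r$ such that
$$T^ga=q\ \text{ on }B_\rho,\qquad \mu\sup_{B_\rho}|a|\le C\|q\|.$$
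\end{defi}

Let $\Lambda\ge1$ be a constant, which will be chosen in Section \ref{sec4}, and set
$$\eps_N=(\Lambda/N)^{1/2}.$$
We always assume that $N\ge N_0:=\max(\Lambda,2m+n)$. Constants may depend on the $p_i$, on $m$ and $\Lambda$, and on the constants in the hypotheses. They never depend on $N$, $\eps$, $\mu$ or the frame.

\begin{prop}\label{peak}
There is a constant $C$ such that $(\eps_N,\sigma_N)\in\CD(1,C)$ for all $N\ge N_0$.
\end{prop}
\begin{proof}
After a unitary change of variables, $g=\diag(1,\eps_N,\dots,\eps_N)$. Let $q\in I_m$ and $f=z_0^{N-m}q$. For $|\beta|\le m$, the monomial $z_0^{N-|\beta|}z_1^{\beta_1}\cdots z_n^{\beta_n}$ has squared norm $\beta!(N-|\beta|)!/N!\lesssim\eps_N^{2|\beta|}$. Hence $\|f\|\lesssim\|q^g\|$.

Choose $a$ with $Ta=f$ and $\sigma_N\|a\|\le\|f\|$. Then $T^ga^g=q^g$ as functions of $w$. By \eqref{bombieri}, on $B_1$ we have $|a^g|\le(1+\eps_N^2)^{N/2}\|a\|\le e^{\Lambda/2}\|a\|$.
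\end{proof}

\section{Uniform division in flat families}\label{sec3}

The goal of this section is to replace the analytic condition defining $\CD(\rho,C)$ by a condition on forms of degree $m+1$.

Consider the graded module $L=S(-k)^r\oplus S$ and its submodules
$$I=0\oplus I,\qquad Z=\ker T\oplus0,\qquad \Gamma_\mu=\{(\mu a,Ta):a\in S(-k)^r\}\quad(0<\mu\le1).$$
All the $\Gamma_\mu$ are isomorphic to $S(-k)^r$, so only three Hilbert polynomials occur. Let $\CQ$ be the set of coherent subsheaves of $\tilde L=\CO(-k)^r\oplus\CO$ that have one of these Hilbert polynomials. It contains the sheaves of $I^g$, $Z^g$ and $\Gamma^g_\mu$ for every invertible $g$ and every $\mu$. We use the following facts; see \cite{nit05}, and note that $\tilde L$ embeds in $\CO^{r+1}$.

\begin{thm}[Grothendieck, Mumford]\label{quot}
The set $\CQ$ is the set of complex points of a projective scheme, and so is compact. There is an integer $m_0$, computable from $n$, $r$ and the three Hilbert polynomials, such that every $\CM\in\CQ$ is $m_0$-regular. For $l\ge m_0$, the subspace $H^0(\CM(l))\subset L_l$ depends continuously on $\CM$, and its dimension is the value of the Hilbert polynomial at $l$.
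\end{thm}

We now fix $m\ge\max(m_0,k)$ so large that $I$ agrees with its saturation in degrees $\ge m$. The modules $Z$ and $\Gamma_\mu$ are already saturated, since $\Gamma_\mu$ is free and $Z$ is the kernel of a map between free modules.

For $\CM\in\CQ$, the module $M=\bigoplus_{l\ge m}H^0(\CM(l))$ has a linear minimal free resolution \cite{eg84}. We realize this resolution inside fixed Hermitian spaces. Let $\phi_0:S\otimes L_m\to L$ be multiplication. For $j\ge1$, let
$$\phi_j:S\otimes S_1^{\otimes j}\otimes L_m\to S\otimes S_1^{\otimes(j-1)}\otimes L_m$$
multiply the first two factors. Define
$$F_0=M_m,\qquad F_j=\ker\big(\phi_{j-1}|_{S_1\otimes F_{j-1}}\big)\subset S_1^{\otimes j}\otimes L_m.$$
Linearity means that each syzygy module is generated by its part of lowest possible degree. Hence
\begin{equation}\label{resolution}
\cdots\to S(-m-1)\otimes F_1\xrightarrow{\phi_1}S(-m)\otimes F_0\xrightarrow{\phi_0}M\to0
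\end{equation}
is the minimal resolution of $M$, and in particular it is finite. The Hilbert series of $M$ determines the numbers $\dim F_j$, which are therefore locally constant on $\CQ$. By induction on $j$, the subspaces $F_j$ depend continuously on $\CM$. The construction commutes with substitution, so $F_j(\CM^g)=F_j(\CM)^g$.

Give $F_j$ the induced norm, and put $F_{-1}=\IC^{r+1}$. Evaluation at $(1,w)$ gives linear maps $\phi_j(w):F_j\to F_{j-1}$, which are uniformly bounded on $B_1$. Since analytification is exact, the complex of analytic sheaves $\CO_{\IC^n}\otimes F_\bullet$ is exact at every $j\ge0$.

We need the existence of privileged neighbourhoods in the following form. For compact $K\subset\IC^n$, let $\mathcal A(K)$ be the Banach space of continuous functions on $K$ that are holomorphic in its interior.

\begin{thm}[{Douady \cite[\S7]{dou66}}]\label{douady}
Let $0\to\CO^{b_l}\to\cdots\to\CO^{b_0}$ be a finite free resolution of a coherent analytic sheaf near $0\in\IC^n$. There are arbitrarily small compact neighbourhoods $K$ of $0$ such that $0\to\mathcal A(K)^{b_l}\to\cdots\to\mathcal A(K)^{b_0}$ is exact and its last map has closed range.
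\end{thm}

\begin{lem}\label{lifting}
For each $\rho\in(0,1]$ there are $\rho'\in(0,\rho)$ and $C$ with the following property. Let $\CM\in\CQ$ and $0\le j\le n$. Let $u:B_\rho\to F_{j-1}$ be a bounded holomorphic map that lies locally in the image of $\phi_j$; for $j\ge1$ this means that $\phi_{j-1}u=0$. Then there is a holomorphic map $v:B_{\rho'}\to F_j$ such that
$$\phi_jv=u,\qquad \sup_{B_{\rho'}}|v|\le C\sup_{B_\rho}|u|.$$
\end{lem}
\begin{proof}
By compactness, it is enough to treat all $\CM$ near a given $\CM_0$. Continuous orthonormal bases identify $F_j(\CM)$ with $F_j(\CM_0)$. Write $\phi^0_j$ for the maps of $\CM_0$. Choose $K\subset B_\rho$ for this complex by Theorem \ref{douady}, and put $Y_j=\mathcal A(K)\otimes F_j$.

The map $\phi_j^0$ has closed range, and its kernel is the range of $\phi^0_{j+1}$. By the open mapping theorem there is $C_1$ such that every $y\in Y_j$ admits $x\in Y_{j+1}$ with
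\begin{equation}\label{open}
\|x\|\le C_1\|y\|,\qquad\|y-\phi^0_{j+1}x\|\le C_1\|\phi_j^0y\|.
\end{equation}
For $\CM$ near $\CM_0$, all the operators $\phi_i-\phi_i^0$ have norm at most $1/(4C_1)$.

We may assume that $u\ne0$. By Cartan's Theorem B on $B_\rho$, there is some $y_0\in Y_j$ with $\phi_jy_0=u$. Given $y_l$, choose $x_l$ by \eqref{open} and put $y_{l+1}=y_l-\phi_{j+1}x_l$. Then $\phi_jy_l=u$ for all $l$, and
$$\|y_{l+1}\|\le C_1\|\phi^0_jy_l\|+\tfrac14\|y_l\|\le C_1\|u\|+\tfrac12\|y_l\|.$$
Thus $\|y_l\|\le3C_1\|u\|$ for large $l$. Take $v=y_l$, and choose $\rho'$ with $B_{\rho'}\subset K$.
\end{proof}

We can now state the finite condition.

\begin{defi}
For $C\ge1$, let $\Sigma_C$ be the set of pairs $(\eps,\mu)\in(0,1]^2$ with the following property. For each frame $g$ of scale $\eps$ and each $q\in I_m^g$, there are $a\in S_{m-k}^r$ and $q_1,\dots,q_n\in I^g_m$ such that
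\begin{equation}\label{test}
z_0q=z_0T^ga+\sum_{i=1}^nz_iq_i,\qquad \mu\|a\|\le C\|q\|,\qquad\|q_i\|\le C\|q\|.
\end{equation}
\end{defi}

By the Tarski--Seidenberg theorem \cite{bcr98}, the set of triples $(C,\eps,\mu)$ with $(\eps,\mu)\in\Sigma_C$ is semialgebraic.

\begin{prop}\label{finite}
Each set $\Sigma_C$ is contained in some $\CD(\rho,C')$, and each set $\CD(\rho,C')$ is contained in some $\Sigma_C$.
\end{prop}
\begin{proof}
Fix a frame $g$ of scale $\eps$, and let $q\in I^g_m$ with $\|q\|=1$.

Suppose that $(\eps,\mu)\in\Sigma_C$. In the chart, \eqref{test} reads $q=T^ga+\sum w_iq_i$. Apply \eqref{test} to each $q_i$, and continue. For every word $J=(i_1,\dots,i_l)$ in $1,\dots,n$ we obtain $q_J$ and $a_J$ with $\|q_J\|\le C^l$ and $\mu\|a_J\|\le C^{l+1}$. Writing $w_J=w_{i_1}\cdots w_{i_l}$, we have
$$q=T^g\sum_{|J|<l}w_Ja_J+\sum_{|J|=l}w_Jq_J .$$
On the ball of radius $1/(2nC)$, the last sum tends to $0$, and the series $\sum w_Ja_J$ converges to a solution of size $\lesssim\mu^{-1}$.

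Conversely, suppose that $(\eps,\mu)\in\CD(\rho,C')$, and let $a$ be the local solution for $q$. Then $(\mu a,q)$ is a section of the analytic sheaf of $\Gamma_\mu^g$, bounded by a uniform constant. Apply Lemma \ref{lifting} to $\Gamma^g_\mu$ with $j=0$. On a smaller ball, we get a holomorphic map $\alpha$ with values in $S^r_{m-k}$ such that
$$\mu\|\alpha(w)\|+\|T^g\alpha(w)\|\lesssim1,$$
and such that the forms $T^g\alpha(w)$ and $q$ have the same value at $(1,w)$.

Therefore $u(w)=q-T^g\alpha(w)$ is a uniformly bounded holomorphic map into $I^g_m$ with $\phi_0u=0$. Apply Lemma \ref{lifting} to $I^g$ with $j=1$. We get $u=\phi_1v$ near $0$, with $\|v(0)\|\lesssim1$. Write
$$v(0)=z_0\otimes q_0-\sum_{i=1}^nz_i\otimes q_i\in S_1\otimes I_m^g.$$
Then $\|q_i\|\lesssim 1$. The equation $u(0)=\phi_1(0)v(0)$ says that $q_0=q-T^g\alpha(0)$. The condition $v(0)\in F_1$ says that $z_0q_0=\sum_{i\ge1}z_iq_i$. Together these give \eqref{test}, with $\alpha(0)$ in place of $a$.
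\end{proof}

\section{Existence of the gap exponent}\label{sec4}

The main task of this section is to prove a converse of Proposition \ref{peak} that loses no power of $N$.

\begin{prop}\label{global}
The constant $\Lambda$ can be chosen so that the following holds. For all $\rho$ and $C$ there is $c>0$ such that, for $N\ge N_0$,
$$(\eps_N,\mu)\in\CD(\rho,C)\quad\Longrightarrow\quad\sigma_N\ge c\mu.$$
\end{prop}

The proof has four steps. Throughout, $\eps=\eps_N$.

{\it Step 1}. Metrics on the syzygy bundles. Let $F_j$ be the spaces in the resolution \eqref{resolution} for $Z$. Put
$$E_0=\CO(N-k)^r,\qquad E_l=F_{l-1}\otimes\CO(N-m-l+1)\quad(l\ge1).$$
We obtain an exact sequence of sheaves on $\IP^n$,
\begin{equation}\label{complex}
\cdots\to E_2\xrightarrow{\phi}E_1\xrightarrow{\phi}E_0\xrightarrow{T}\CO(N).
\end{equation}
The line bundles carry their Fubini--Study metrics. For $s\in F_j$ and $x\in\IP^n$, we set $|s|_x=\|s^g\|$, where $g$ is any frame of scale $\eps$ centred at $x$. Two such frames differ by a unitary factor on the right, so this is well defined. We use the K\"ahler form $\omega=\eps^{-2}\sqrt{-1}\,\partial\dbar\log|z|^2$.

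Fix a frame $g$, and let $g'$ be a frame centred at $x'=[g(1,w)]$. We have $g'g'^*=\eps^2+(1-\eps^2)\pi_{x'}$, where $\pi_{x'}$ is the orthogonal projection onto the line $x'$. Hence
$$(g^{-1}g')(g^{-1}g')^*=\Phi(\eps,w):=\diag(\eps^2,1,\dots,1)+\frac{1-\eps^2}{1+\eps^2|w|^2}\binom1w\binom1w^{\!*}.$$
The matrix $\Phi$ is smooth and positive definite on $[0,1]\times\IC^n$, including at $\eps=0$, and $\Phi(\eps,0)=1$. By polar decomposition,
$$|s|_{x'}=\big\|(s^g)^{\Phi(\eps,w)^{1/2}}\big\|.$$
So in the trivialization $s\mapsto s^g$, our metric is the restriction to the subspace $F_j^g$ of a single smooth family of inner products on $S_1^{\otimes j}\otimes L_m$, parametrized by $(\eps,w)$. This has two consequences.

First, in an orthonormal basis of $F_j^g$ the metric is the identity at $w=0$, and its first two derivatives there are bounded. The form $\omega$ is Euclidean at $w=0$. For $j<n$, the curvature of the trivial bundle $F_j$ with this metric is therefore at least $-C_2\omega$ in the sense of Nakano, where $C_2\ge 0$ depends only on $n,m,k,r$. We fix
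$$\Lambda=2C_2+2.$$
For $1\le l\le n$, the Nakano curvature of $E_l\otimes K_{\IP^n}^{-1}$ is then at least $(\eps^2(N-m)-C_2)\omega\ge\omega$. The H\"ormander--Nakano estimate \cite[Chapters VII and VIII]{dem12} gives the following.
\begin{itemize}
\item[(H)] For $1\le l\le n$, each smooth $\dbar$-closed $E_l$-valued $(0,l)$-form $u$ equals $\dbar v$ for a smooth $v$ with $\|v\|_{L^2}\le\|u\|_{L^2}$.
\end{itemize}
Here and below, $L^2$ norms are taken with respect to $\omega$.

Second, trivialize the line bundles by evaluation at $g(1,w)$. On $B_1$ their weights lie between $e^{-\Lambda}$ and $1$. So on $B_1$ all our metrics, including $\omega$, are uniformly comparable to the constant ones. The maps in \eqref{complex} become $T^g$ and the maps $\phi_j(w)$ of $Z^g$. In particular, the maps $\phi$ are uniformly bounded.

Let $D(x,\rho)$ denote the ball for the distance of $\omega$, normalized so that the distance from $0$ to $w$ in a chart is $\eps^{-1}\arctan(\eps|w|)$. For $\rho\le1$ we have $D(x,\rho/2)\subset B_\rho\subset D(x,\rho)$ in a chart centred at $x$. Lemma \ref{lifting} for $Z^g$ now takes the following form.
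\begin{itemize}
\item[(L)] For each $\rho\le1/2$ there is $\rho^*\in(0,\rho)$ with this property. If $0\le l<n$ and $u$ is a bounded holomorphic section of $E_l$ on $D(x,\rho)$ that is killed by the outgoing map in \eqref{complex}, then $u=\phi v$ on $D(x,\rho^*)$, with $v$ holomorphic and $\sup|v|\lesssim\sup|u|$.
\end{itemize}

{\it Step 2}. Local solutions. Assume that $(\eps,\mu)\in\CD(\rho,C)$, and let $f\in I_N$. Take a frame $g$ centred at $x$, and an orthonormal basis $(q_i)$ of $I_m^g$. By Lemma \ref{lifting} for $I^g$ with $j=0$, we can write $f^g=\sum b_iq_i$ on a ball of uniform radius, with $\sup|b_i|\lesssim\sup_{B_{1/4}}|f^g|$. By assumption, $q_i=T^ga_i$ on $B_\rho$ with $\sup|a_i|\le C/\mu$.

Hence there is a uniform radius $\rho_0\in(0,1/4)$ such that, for every $x$, some holomorphic section $a_x$ of $E_0$ on $D(x,\rho_0)$ satisfies
\begin{equation}\label{local}
Ta_x=f,\qquad\sup|a_x|\lesssim\mu^{-1}\sup_{D(x,1/4)}|f|.
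\end{equation}

{\it Step 3}. Cochains with bounds. Put $\rho_{l+1}=(\rho_l/2)^*$ for $0\le l<n$, and $\tau=\rho_n/8$. Choose a maximal $\tau$-separated set $\{x_i\}$ in $\IP^n$. By volume comparison, the balls $D(x_i,1)$ have uniformly bounded overlap. There is a smooth partition of unity $\{\chi_i\}$ with $\chi_i$ supported in $D(x_i,2\tau)$ and $|\dbar\chi_i|\lesssim1$. Put $f_i=\sup_{D(x_i,1/4)}|f|$. The sub-mean value inequality in the charts gives
\begin{equation}\label{mean}
\sum_if_i^2\lesssim\sum_i\int_{D(x_i,1)}|f|^2\omega^n\lesssim\|f\|_{L^2}^2.
\end{equation}

We consider ordered tuples $(i_0,\dots,i_l)$, with repetitions allowed, for which the balls $D(x_{i_j},2\tau)$ have a common point. Let $\delta$ be the \v Cech coboundary. For $0\le l\le n$ we construct holomorphic sections $c^l_{i_0\cdots i_l}$ of $E_l$ on $D(x_{i_0},\rho_l)$ such that
\begin{equation}\label{cochain}
Tc^0=f,\qquad\phi c^{l}=\delta c^{l-1}\ \ (l\ge1),\qquad\sup|c^l_{i_0\cdots i_l}|\lesssim\mu^{-1}\sum_jf_{i_j}.
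\end{equation}

Start with $c^0_i=a_{x_i}$ from \eqref{local}. Suppose that $c^l$ is known, with $l<n$. The distance from $x_{i_0}$ to $x_{i_1}$ is less than $4\tau\le\rho_l/2$. So every term of $(\delta c^l)_{i_0\cdots i_{l+1}}$ is defined on $D(x_{i_0},\rho_l/2)$. This section is killed by the outgoing map, because $\delta f=0$ and $\delta\delta=0$. Property (L) lifts it to a section $c^{l+1}_{i_0\cdots i_{l+1}}$ with the required bound.

{\it Step 4}. The global solution. Define smooth $E_l$-valued $(0,l)$-forms by
$$u_l=\sum\chi_{i_0}\,\dbar\chi_{i_1}\wedge\cdots\wedge\dbar\chi_{i_l}\;c^l_{i_0\cdots i_l}.$$
Each index occurs in a bounded number of tuples. So \eqref{mean} and \eqref{cochain} give $\|u_l\|_{L^2}\lesssim\mu^{-1}\|f\|_{L^2}$. We also have
$$Tu_0=f,\qquad\phi u_{l+1}=\dbar u_l\ \ (l<n),\qquad\dbar u_n=0.$$
To check the middle identity, insert $\phi c^{l+1}=\delta c^l$. The terms that omit $i_j$ with $j\ge1$ add up to zero, since $\sum\dbar\chi_i=0$. The terms that omit $i_0$ add up to $\dbar u_l$, since $\sum\chi_i=1$.

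Put $v_{n+1}=0$. For $l=n,\dots,1$ in turn, use (H) to solve
$$\dbar v_l=u_l-\phi v_{l+1}.$$
The right-hand side is closed. For $l=n$ this holds by degree, and for $l<n$ its $\dbar$ is $\phi u_{l+1}-\phi(u_{l+1}-\phi v_{l+2})=0$. The same computation shows that $a=u_0-\phi v_1$ is holomorphic. Thus $a\in S_{N-k}^r$, $Ta=f$ and $\|a\|_{L^2}\lesssim\mu^{-1}\|f\|_{L^2}$. Since $\dim S_{N-k}\le\dim S_N$, formula \eqref{bombieri} yields $\|a\|\lesssim\mu^{-1}\|f\|$. This proves Proposition \ref{global}. \qed

\begin{proof}[Proof of the first two assertions of Theorem \ref{division}]
Define
$$\mu_C(\eps)=\sup\{\mu:(\eps,\mu)\in\Sigma_C\}\in[0,1],$$
with $\sup\varnothing=0$. This is a semialgebraic function of $(C,\eps)$. Let $C$ be sufficiently large. Propositions \ref{peak} and \ref{finite} give $\sigma_N\le\mu_C(\eps_N)$ for all $N\ge N_0$. Propositions \ref{finite} and \ref{global} give $\mu_C(\eps_N)\lesssim\sigma_N$.

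Near $0^+$, a semialgebraic function of one variable either vanishes identically or has a Puiseux expansion with a non-zero leading term \cite{bcr98}. Since $0<\mu_C(\eps_N)\le1$, we conclude that $\mu_C(\eps)$ is asymptotic to a positive multiple of $\eps^\nu$, with $\nu\ge0$ rational. Hence $\sigma_N\asymp N^{-\nu/2}$. In particular, $\nu$ is the same for all large $C$.

Suppose that the coefficients are algebraic. Gr\"obner bases give the three Hilbert polynomials and a degree from which $I$ is saturated. Theorem \ref{quot} then gives $m$, and hence a first-order formula for $\mu_C(\eps)$ over the real algebraic numbers. For integers $s\ge0$ and $s'\ge1$, consider the sentence
\begin{quote}
for every sufficiently large $C$ there is $c\in(0,1)$ such that $c\eps^s\le\mu_C(\eps)^{s'}\le\eps^s/c$ whenever $0<\eps<c$.
\end{quote}
It is true exactly when $s/s'=\nu$, and Tarski's algorithm decides it. We test the pairs $(s,s')$ in turn until one succeeds.
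\end{proof}

\section{The possible exponents}\label{sec5}

\subsection{Smooth and singular schemes}\label{smoothsec}

We first complete the proofs of Theorems \ref{division} and \ref{main}, and prove the equivalence in Theorem \ref{exponents}.

\begin{lem}\label{lower}
If $X\ne\varnothing$, then $\nu\ge1$. If $X$ is not smooth, then $\nu\ge2$.
\end{lem}
\begin{proof}
Let $x\in X$, and choose unitary coordinates with $x=[1:0:\cdots:0]$. The germs $P_i(y)=p_i(1,y)$ generate a non-zero ideal $\mathfrak a\subset\mathfrak m$ in the local ring $(\CO_{\IC^n,0},\mathfrak m)$. By Nakayama's lemma, some combination $P=\sum c_iP_i$ with constant coefficients is not in $\mathfrak{ma}$. Let $e\ge1$ be its order of vanishing at $0$.

If the map $\mathfrak a/\mathfrak{ma}\to\mathfrak m/\mathfrak m^2$ is injective, then $\mathfrak a$ is generated by part of a coordinate system, and $X$ is smooth at $x$. So at a non-smooth point we can choose $P$ with $e\ge2$.

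Let $g=\diag(1,\eps,\dots,\eps)$ and $q=(z_0^{m-k}\sum c_ip_i)^g$. Then $\|q\|\lesssim\eps^e$. If $T^ga=q$ near $w=0$, the substitution $w=y/\eps$ shows that
$$\sum a_i(0)P_i\equiv P\pmod{\mathfrak{ma}}.$$
This confines $a(0)$ to an affine subspace of $\IC^r$ that does not depend on $\eps$ and does not contain $0$. Hence $|a(0)|\gtrsim1$. Proposition \ref{peak} gives $\sigma_N\lesssim\eps_N^e$, that is, $\nu\ge e$.
\end{proof}

\begin{lem}\label{upper}
If $X$ is smooth, then $\nu\le1$.
\end{lem}
\begin{proof}
By Proposition \ref{global}, it is enough to find $\rho$ and $C$ such that $(\eps,\eps)\in\CD(\rho,C)$ for all small $\eps$.

Cover $\IP^n$ by finitely many open sets, each relatively compact in a coordinate chart on which $\CO(1)$ is trivialized. We may assume that each chart is of one of two kinds. In the first, some $p_i$ has no zero. In the second, the ideal of $X$ is generated by coordinates $\zeta_1,\dots,\zeta_b$ that are among the $p_i$. The forms involved have fixed degrees, so changes of trivialization cost only bounded factors. On charts of the first kind we simply divide by $p_i$.

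In a chart of the second kind, write $\Delta(\xi,s)$ for the polydisc with centre $\xi$ and radius $s$. Let $\xi$ be the centre of the frame. There are uniform constants $\theta,\rho>0$ with $B_\rho\subset\Delta(\xi,\theta\eps/2)$ and $\Delta(\xi,3\theta\eps)\subset B_1$. Let $q\in I^g_m$ with $\|q\|=1$, so that $|q|\lesssim1$ on $B_1$.

If $|\xi_i|\ge\theta\eps$ for some $i\le b$, then $|q/\zeta_i|\lesssim\eps^{-1}$ on $B_\rho$. Otherwise put $\xi'=(0,\dots,0,\xi_{b+1},\dots,\xi_n)$. Then $B_\rho\subset\Delta(\xi',2\theta\eps)\subset B_1$, and $q$ vanishes where $\zeta_1=\cdots=\zeta_b=0$. On $\Delta(\xi',2\theta\eps)$, set these variables equal to zero one at a time, and apply the Schwarz lemma to the successive differences. This gives $q=\sum_{i\le b}\zeta_ia_i$ with $|a_i|\lesssim\eps^{-1}$.
\end{proof}

The two lemmas complete the proof of Theorem \ref{division}. By Lemma \ref{purify},
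$$\kappa(h)=\nu-1.$$
If $h$ has algebraic entries, the forms in that lemma have algebraic coefficients that can be computed from $h$. Theorem \ref{main} and the equivalence in Theorem \ref{exponents} follow.

\subsection{Realization of all rational exponents}

Let $\kappa\ge1$ be rational, and put $a=\lfloor\kappa\rfloor$. Since $\kappa/(2a)\in[1/2,1)$, there are integers $c\ge b\ge a$ with $c/(b+c)=\kappa/(2a)$. Put $\theta=2a/(b+c)\in(0,1]$. Then
\begin{equation}\label{theta}
\theta c=2a-\theta b=\kappa\ge a.
\end{equation}
We use the nine variables $s,x,y,e_1,\dots,e_6$, and the degree $k=c+1$. Let $P=s^{c-a}y^a$ and $Q=s^{c-b}x^b$. Our forms are
$$p_1=Pe_1+x^ce_3+y^ce_4,\qquad p_2=Qe_1+Pe_2+x^ce_5+y^ce_6,$$
together with all monomials of degree $k$ that have degree at least $2$ in the $e_j$.

\begin{prop}\label{example}
For these forms, $\sigma_N^2\asymp N^{-1-\kappa}$.
\end{prop}
\begin{proof}
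Let $N$ be large, and write $\eps=N^{-1/2}$. We repeatedly use the following rule. If a variable occurs with exponent $j$ in a monomial of degree $l$, then multiplication by that variable multiplies the norm by $((j+1)/(l+1))^{1/2}$.

The operator $TT^*$ preserves the degree in the $e_j$, and it vanishes in $e$-degree $0$.

Let $v$ be a monomial of degree $N$ and of $e$-degree at least $2$. Write $v=pv'$, where the generator $p$ is a product of two $e$-variables and the $(k-2)$-th power of the most frequent variable of $v$. By the rule, $\|v\|\gtrsim\eps^2\|v'\|$. The monomial generators contribute diagonal terms to $TT^*$, and the other terms are positive semidefinite. So $TT^*\gtrsim N^{-2}\ge N^{-1-\kappa}$ in $e$-degrees at least $2$.

In $e$-degree $1$, the map $T$ is unitarily equivalent to $\eps R$, where
$$R(u_1,u_2)=(Pu_1+Qu_2,\ Pu_2,\ x^cu_1,\ y^cu_1,\ x^cu_2,\ y^cu_2)$$
and $u_1,u_2\in\IC[s,x,y]_{N-k}$. It remains to show that the least singular value of $R$ is $\asymp\eps^\kappa$. For a monomial $u=s^ix^jy^l$, put $\xi=\eps\sqrt{j+1}$ and $\eta=\eps\sqrt{l+1}$.

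For the upper bound, take the monomial $u$ of degree $N-k-c$ with $l=0$ and $j=\lfloor N^{1-\theta}\rfloor$. Then $i\asymp N$, $\xi\asymp\eps^\theta$ and $\eta=\eps$. The vector $(Qu,-Pu)$ has norm $\gtrsim\eps^{\theta b}\|u\|$. The first component of its image is $0$. The other five components have norms comparable to $\|u\|$ times
$$\eps^{2a},\quad\eps^{\theta(b+c)},\quad\eps^{c+\theta b},\quad\eps^{\theta c+a},\quad\eps^{c+a}.$$
By \eqref{theta}, each of these is at most $\eps^{2a}$. So the least singular value is $\lesssim\eps^{2a-\theta b}=\eps^\kappa$.

For the lower bound, suppose that $R(u_1,u_2)=(R_1,\dots,R_6)$ has norm at most $1$. Split $u_j=u_j'+u_j''$, where $u_j'$ collects the monomials with $\max(\xi,\eta)\ge\eps^\theta$. The last four components give $\|u_j'\|\lesssim\eps^{-\theta c}=\eps^{-\kappa}$. The remaining monomials satisfy $i\asymp N$, $\xi<\eps^\theta$ and $\eta\ge\eps$. So the second component gives $\|u_2''\|\lesssim\eps^{-a}\le\eps^{-\kappa}$.

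To bound $u_1''$, we use the identity $P^2u_1=PR_1-QR_2$. It shows that the coefficient of a monomial $u$ in $u_1''$ equals the coefficient of $Pu$ in $R_1$ minus the coefficient of $P^2u/Q$ in $R_2$. The second term is absent if $Q$ does not divide $P^2u$. By the rule,
$$\|Pu\|\asymp\eta^a\|u\|\ge\eps^\kappa\|u\|,\qquad\|P^2u/Q\|\asymp\eta^{2a}\xi^{-b}\|u\|\ge\eps^\kappa\|u\|.$$
The maps $u\mapsto Pu$ and $u\mapsto P^2u/Q$ are injective on monomials. Summing squares, we obtain $\|u_1''\|\lesssim\eps^{-\kappa}$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{exponents}]
Regard the forms above as symmetric tensors in $(\IC^9)^{\otimes k}$. Let $\tau_{ij}$ exchange the sites $i$ and $j$, and put
$$h=\sum_ip_ip_i^*+(1-\tau_{12}).$$
The tensor $s^{\otimes N}$ lies in $\ker H_N$, so $h$ is frustration-free. The operator $H_N$ preserves $\Sym^N\IC^9$ and its orthogonal complement. On the first space, its least positive eigenvalue is $\asymp N^{-\kappa}$, by Lemma \ref{symmetric} and Proposition \ref{example}.

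In every non-trivial irreducible representation of the symmetric group, $\sum_{i<j}(1-\tau_{ij})\ge N$; see \cite{ds81}. So on the complement we have $H_N\gtrsim N^{-1}\sum_{i<j}(1-\tau_{ij})\ge1$. Therefore $\gamma_N\asymp N^{-\kappa}$.
\end{proof}

For example, $(a,b,c)=(1,1,2)$ gives a three-body interaction with $\gamma_N\asymp N^{-4/3}$.

\section{Applications}\label{sec6}

\subsection{Random circuits}

The passage from moment operators to mean-field Hamiltonians is the one used in \cite{bv10}.

\begin{proof}[Proof of Corollary \ref{circuits}]
Write $W_U=(U\otimes\bar U)^{\otimes t}$, and regard $h=1-\int W_U\,d\lambda(U)$ as an operator on $k$ sites of dimension $d^{2t}$. It is self-adjoint, $0\le h\le2$, and
$$\langle hv,v\rangle=\tfrac12\int\|W_Uv-v\|^2\,d\lambda(U).$$
So $h\ne0$ unless all gates are scalar, and $\ker H_N$ is the space of $G_N$-invariant vectors. This space is the range of $\Pi_N$. It contains the identity operator, so $h$ is frustration-free. Moreover,
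$$1-M_N=\frac{N^{k-1}(N-k)!}{2\,N!}H_N,\qquad 0\le M_N\le1.$$
The first assertion now follows from Theorems \ref{main} and \ref{exponents}.

After $l$ steps, $\|M_N^l-\Pi_N\|\le\exp(-clN^{-1-\kappa})$. The diamond norm of a linear map on $D\times D$ matrices is at most $D$ times its operator norm for the Hilbert--Schmidt inner product. Taking $D=d^{Nt}$ gives the second assertion.
\end{proof}

\subsection{Ferromagnets on graphs}

Here we use a standard comparison along paths.

\begin{proof}[Proof of Corollary \ref{graphs}]
Since $\ker h$ consists of symmetric tensors, $h_{12}$ and $h_{21}$ have the same kernel, and it is contained in $\ker(1-\tau_{12})$. Thus $h_{21}\asymp h_{12}$ and $1-\tau_{12}\lesssim h_{12}$.

Join $i$ to $j$ by a shortest path $i=i_0,\dots,i_l=j$. Let $\pi$ be the product of the transpositions along $i_1,\dots,i_l$ that moves the site $j$ to $i_1$. For every vector $\psi$,
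$$\|h_{ij}^{1/2}\psi\|=\|h_{i_0i_1}^{1/2}\pi\psi\|\le\|h_{i_0i_1}^{1/2}\psi\|+\|h\|^{1/2}\sum_{b=1}^{l-1}\|(1-\tau_{i_bi_{b+1}})\psi\|.$$
By the Cauchy--Schwarz inequality, $h_{ij}\lesssim(\diam G)H_G$, with a constant that depends only on $h$. Summing over $i$ and $j$ gives $H_N\lesssim N(\diam G)H_G$. Clearly $\ker H_N\subset\ker H_G$, so the two kernels coincide. The gap of $H_G$ is therefore $\gtrsim\gamma_N/(N\diam G)$, and Theorem \ref{main} finishes the proof.
\end{proof}

\end{document}
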